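\documentclass[12pt]{amsart}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Range dimension of eigenmaps]{Partial transposition of the Gram operator and the range dimension of eigenmaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:S^m\to S^n$ be an eigenmap between round spheres, that is, a map whose
components are harmonic homogeneous polynomials of a common degree $k$. In this
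paper, we prove that $n+1\geq (m+1)^{13/12}/(20(k!)^2)$ whenever $k\geq2$. Thus
the least range dimension grows faster than linearly in $m$ in every fixed
degree $k\ge2$. As a consequence, in each such degree only finitely many spheres
admit an eigenmap to themselves or to a sphere of smaller dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $x=(x_1,\cdots,x_{m+1})$ be the coordinates of $\R^{m+1}$, $m\geq 1$, and
let $S^m$ be the unit sphere. Let $f_1,\cdots,f_{n+1}$ be real harmonic
homogeneous polynomials of degree $k\geq1$ such that
\begin{equation}\label{eq:eigenmap}
f_1(x)^2+\cdots+f_{n+1}(x)^2=|x|^{2k}.
\end{equation}
Then $f=(f_1,\cdots,f_{n+1})$ maps $S^m$ to $S^n$. We call $f$ a
\emph{$k$-eigenmap} and $n$ its \emph{range dimension}. Eigenmaps are exactly
the nonconstant harmonic maps of constant energy density between round spheres,
see \cite[Chapter VIII]{ER}. The $1$-eigenmaps are the linear isometric
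embeddings. An orthogonal basis of the spherical harmonics of degree $k$,
suitably normalized, gives a $k$-eigenmap whose range dimension is of order
$m^k$ for fixed $k$.

Eigenmaps with a small range dimension are much harder to find. They are of
particular interest because they are the building blocks of Smith's harmonic
joins \cite{S}. Do Carmo and Wallach \cite{DW} asked how small the range
dimension of an isometric minimal immersion between spheres can be. The
existence and classification of eigenmaps between given spheres appears in the
problem list of Eells and Lemaire \cite{EL}, and the range dimension has been
studied at length since then, see \cite{T2}. We consider the following
asymptotic form of the question.

\begin{problem}\label{prob}
Fix $k\geq2$. Are there infinitely many $m$ for which a $k$-eigenmap
$S^m\to S^n$ exists with $n\leq m$? More generally, is there a constant $C$ such
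that this happens with $n\leq Cm$?
\end{problem}

\begin{remark}
Both hypotheses on the components matter. For a unit vector $e$, the quadratic
map $x\mapsto 2\la x,e\ra x-|x|^2e$ sends $S^m$ to itself for every $m$. In fact
every homotopy class of self-maps of $S^m$ contains a polynomial map, by Wood
\cite{W} for odd $m$ and by Qian and Tang \cite{QT} for even $m$. It also
contains a harmonic map, by Fu, Hong and Wang \cite{FHW}.
\end{remark}

The following results bear on Problem \ref{prob}.
\begin{itemize}
\item Examples with $n\leq m$ exist in low dimensions. They include the Hopf
maps, the Hopf construction $S^{19}\to S^{16}$, and the gradients of Cartan's
isoparametric cubics, which are $2$-eigenmaps $S^m\to S^m$ for $m=4,7,13,25$,
see \cite{ER}. Further constructions and non-existence results for quadratic
eigenmaps are due to Gauchman and Toth \cite{GT}, Tang \cite{Ta}, and He, Ma and
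Xu \cite{HMX}.
\item Wood \cite{W} proved that a polynomial map $S^m\to S^n$ is constant if a
power of $2$ lies in the interval $(n,m]$. Hence $n>m/2$ for every eigenmap.
\item Toth studied the range dimension by means of operators on the moduli space
of eigenmaps, see \cite{T1,T2}. To our knowledge, the published lower bounds that
apply to all $k$-eigenmaps are at most linear in $m$.
\item An orthogonal multiplication $F:\R^r\times\R^r\to\R^n$ gives the
$2$-eigenmap $(|x|^2-|y|^2,2F(x,y))$ from $S^{2r-1}$ to $S^n$. For these special
maps, and when $F$ has integer coefficients, Hrube\v{s}, Wigderson and Yehudayoff
\cite{HWY} proved by a combinatorial argument that $n\geq cr^{6/5}$.
\end{itemize}

In the present paper, we answer both questions in Problem \ref{prob} in the
negative, in every degree. By dominating the Gram operator of a quadratic
eigenmap by an operator that behaves simply under partial transposition
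(Proposition \ref{prop:dom}), and then comparing the third tensor powers of the
two operators, we obtain the following estimates.

\begin{theorem}\label{thm:main}
Let $f:S^m\to S^n$ be a $k$-eigenmap.

(A) For all $k\geq2$, the range dimension satisfies
\[
n+1\geq\frac{(m+1)^{13/12}}{20\,(k!)^2}.
\]

(B) For $k=2$, the range dimension satisfies
\[
n+1\geq\frac{(m+1)^{13/12}}{60}.
\]
\end{theorem}

\begin{remark}
We assume no equivariance, conformality or integrality, and the components of $f$
need not be orthogonal with equal norms in $L^2(S^m)$. The proof gives more than
a bound on the number of components. It bounds the Hilbert--Schmidt norm of their
Gram matrix, see Theorem \ref{thm:restate}.
\end{remark}

Since the exponent $13/12$ is greater than $1$, Theorem \ref{thm:main} has the
following consequence.

\begin{corollary}\label{cor:main}
Let $k\geq2$ and $C\geq1$. If there is a $k$-eigenmap $S^m\to S^n$ with
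$n\leq Cm$, then
\[
m<\big(20\,C\,(k!)^2\big)^{12}.
\]
Moreover, for every $\varepsilon>0$ and all sufficiently large $m$, a
$k$-eigenmap $S^m\to S^n$ with $n\leq m$ is either an isometry or satisfies
$k\geq(\frac1{24}-\varepsilon)\log m/\log\log m$.
\end{corollary}

\begin{remark}
Two questions remain open. We do not determine the true order of growth of the
least range dimension, and we have no reason to think that $13/12$ is optimal.
Also, our constant depends on $k$, so we do not exclude eigenmaps $S^m\to S^m$ in
infinitely many dimensions whose degrees tend to infinity.
\end{remark}

\begin{remark}
Our method uses only linear algebra and convexity. The Gram operator goes back to
do Carmo and Wallach \cite{DW}, and the degree lowering to Toth \cite{T1}. Two
devices are borrowed from quantum information theory: partial transposition
\cite{Pe}, and the normalization of a completely positive map that underlies the
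recovery map of Petz \cite{Pz}. Everything that we need is proved below.
\end{remark}

\section{Preliminaries}

In this section, we introduce the Gram operator of an eigenmap and the partial
transposition. We then reduce Theorem \ref{thm:main} to an estimate for the norm
of the Gram operator.

Throughout, $d=m+1\geq2$ and $N=n+1$, and all vector spaces are real. The symbol
$\|\cdot\|$ always denotes the Euclidean norm of a tensor. For matrices and
operators this is the Hilbert--Schmidt norm, with inner product
$\la Y,Z\ra=\tr(Y^{t}Z)$. For symmetric operators, $X\leq X'$ means that $X'-X$
is positive semi-definite. For a vector $B$, we write $|B\ra\la B|$ for the
operator $Y\mapsto\la B,Y\ra B$. We often use the Cauchy--Schwarz inequality in
the form
\begin{equation}\label{eq:cs}
|\tr(Y^2)|\leq\|Y\|^2 .
\end{equation}

\subsection{The Gram operator}

Let $f=(f_1,\cdots,f_N)$ be a $k$-eigenmap on $\R^d$. Write
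$f_\alpha(x)=\la F_\alpha,x^{\otimes k}\ra$, where $F_\alpha\in(\R^d)^{\otimes k}$
is a symmetric tensor. Since $f_\alpha$ is harmonic, the contraction of
$F_\alpha$ over any two indices vanishes. The \textbf{Gram operator} of $f$ is
\[
T(f)=\sum_{\alpha=1}^N|F_\alpha\ra\la F_\alpha|.
\]

For $0\leq r\leq k$, let $F_\alpha^{(r)}$ be $F_\alpha$ regarded as a
$d^{k-r}\times d^r$ matrix, and set
\[
T_r(f)=\sum_\alpha (F_\alpha^{(r)})^{t}F_\alpha^{(r)} .
\]
This operator on $(\R^d)^{\otimes r}$ is the partial trace of $T(f)$ over $k-r$
factors. In particular, it has the same trace as $T(f)$.

\begin{lemma}\label{lem:lower}
For $1\leq r\leq k$, the operator $T_r(f)$ is a positive multiple of the Gram
operator of an $r$-eigenmap on $\R^d$. Moreover,
\[
\tr T(f)=\Theta_k:=\prod_{j=1}^k\frac{d+2j-2}{j}.
\]
\end{lemma}

\begin{proof}
When $k=1$, equation \eqref{eq:eigenmap} says that $T(f)=I$, and both assertions
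hold. Let $k\geq2$. Applying the Laplacian to \eqref{eq:eigenmap}, we get
\[
\sum_{\alpha,i}(\partial_if_\alpha)^2=k(d+2k-2)|x|^{2k-2}.
\]
Hence the polynomials $\partial_if_\alpha/\sqrt{k(d+2k-2)}$ are the components of
a $(k-1)$-eigenmap $f'$. The tensor of $\partial_if_\alpha$ is
$kF_\alpha(i,\cdot,\cdots,\cdot)$, so
\[
T(f')=\frac{k}{d+2k-2}\,T_{k-1}(f).
\]
Both assertions follow by induction on $k$.
\end{proof}

\subsection{Partial transposition}

We identify $\R^d\otimes\R^d$ with the space of $d\times d$ matrices, and denote
by $\Lambda$ the subspace of skew-symmetric matrices. Let $X=(X_{ij,uv})$ be a
symmetric operator on $\R^d\otimes\R^d$. Its \textbf{partial transpose} and its
\textbf{skew part} are
\[
(X^\Gamma)_{ij,uv}=X_{iv,uj},\qquad X^-=\tfrac12(X-X^\Gamma).
\]
The map $X\mapsto X^\Gamma$ is an isometric involution of the space of symmetric
operators. Thus $X^-$ is the orthogonal projection of $X$ to
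\[
\mathcal W=\{W: W^t=W,\ W^\Gamma=-W\}.
\]
An operator $W$ belongs to $\mathcal W$ if and only if $W_{ij,uv}$ is
skew-symmetric both in $(i,u)$ and in $(j,v)$. Therefore
$\mathcal W=\Lambda\otimes\Lambda$, where $(E\otimes E')_{ij,uv}=E_{iu}E'_{jv}$.

To a finite family $(B_\mu)$ of $d\times d$ matrices we associate two operators:
\begin{equation}\label{eq:XL}
X=\sum_\mu|B_\mu\ra\la B_\mu|,\qquad L(Y)=\sum_\mu B_\mu^{t}YB_\mu .
\end{equation}
Every $X\geq0$ arises in this way. Since $L(Y^t)=L(Y)^t$, the operator $L$
preserves $\Lambda$ and its orthogonal complement.

\begin{lemma}\label{lem:XL}
With the notation \eqref{eq:XL}, we have $\|L\|=\|X\|$,
$\|L|_\Lambda\|=\|X^-\|$, and
\begin{equation}\label{eq:skewtrace}
\sum_\mu\big[(\tr B_\mu)^2-\tr(B_\mu^2)\big]=2\tr(L|_\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
We have $L(Y)_{jv}=\sum_{i,u}X_{ij,uv}Y_{iu}$. So the matrix of $L$ is obtained
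by rearranging the entries of $X$, and $\|L\|=\|X\|$. Let $\tau(Y)=Y^t$. The same
rearrangement takes $X^\Gamma$ to $\tau L=L\tau$, and hence $X^-$ to
$L(1-\tau)/2$. As $(1-\tau)/2$ is the orthogonal projection to $\Lambda$, we get
$\|L|_\Lambda\|=\|X^-\|$. Finally,
\[
\tr L=\sum_{i,u}X_{ii,uu}=\sum_\mu(\tr B_\mu)^2,\qquad
\tr(L\tau)=\sum_{i,u}X_{iu,ui}=\sum_\mu\tr(B_\mu^2),
\]
and the difference is \eqref{eq:skewtrace}.
\end{proof}

\subsection{A reduction of the problem}

Define
\[
p_{d,k}:=\sup\left\{\frac{\|T(f)\|^2}{(\tr T(f))^2}\ \Big|\
f\text{ is a $k$-eigenmap on }\R^d\right\}.
\]
The number of components of $f$ is not restricted in this supremum. If $f$ has
$N$ components, then $T(f)$ has rank at most $N$. The Cauchy--Schwarz inequality
for its eigenvalues gives $(\tr T(f))^2\leq N\|T(f)\|^2$, and so
\[
N\geq 1/p_{d,k}.
\]
Theorem \ref{thm:main} is therefore a consequence of the following statement.

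\begin{theorem}\label{thm:restate}
The following estimates hold for all $d\geq2$:
\begin{itemize}
\item[(a)] $p_{d,k}\leq20\,(k!)^2\,d^{-13/12}$ for all $k\geq2$;
\item[(b)] $p_{d,2}\leq60\,d^{-13/12}$.
\end{itemize}
\end{theorem}

The proof of (a) is an induction on $k$ that starts from (b). We therefore begin
with quadratic eigenmaps.

\section{Trace estimates for quadratic eigenmaps}\label{sec:trace}

In this section and the next, $f$ is a fixed $2$-eigenmap on $\R^d$, and
$T=T(f)$. Write $f_\alpha(x)=x^tA_\alpha x$ with $A_\alpha$ symmetric and
traceless. An orthogonal change of coordinates in the range, and the removal of
zero components, do not change $T$. So we may assume that
\[
\la A_\alpha,A_\beta\ra=t_\alpha\delta_{\alpha\beta},\qquad t_\alpha>0.
\]
The numbers $t_\alpha$ are the nonzero eigenvalues of $T$. Set
\[
\Phi(Y)=\sum_\alpha A_\alpha YA_\alpha,\qquad \kappa=\frac{d+2}{2}\leq d.
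\]
Thus $(T,\Phi)$ is the pair \eqref{eq:XL} of the family $(A_\alpha)$. The operator
$\Phi$ is symmetric.

\begin{lemma}\label{lem:basic}
The following statements hold.
\begin{itemize}
\item[(i)] For every $d\times d$ matrix $D$,
\begin{equation}\label{eq:three}
\begin{split}
\sum_\alpha\big[\la A_\alpha,D\ra^2+\la A_\alpha,D^tA_\alpha D\ra
&+\tr(DA_\alpha DA_\alpha)\big]\\
&=(\tr D)^2+\|D\|^2+\tr(D^2).
\end{split}
\end{equation}
\item[(ii)] $\sum_\alpha A_\alpha^2=\kappa I$ and $\sum_\alpha t_\alpha=d\kappa$.
\item[(iii)] $\Phi(A_\beta)=(1-t_\beta/2)A_\beta$ for every $\beta$.
\item[(iv)] All eigenvalues of $\Phi$ lie in $[-\kappa,\kappa]$. Moreover
$t_\alpha\leq3d$, and $\|\Phi\|^2=\sum_\alpha t_\alpha^2\leq3d^3$.
\end{itemize}
\end{lemma}

\begin{proof}
Polarizing the identity $\sum_\alpha(x^tA_\alpha x)^2=|x|^4$, we obtain
\begin{equation}\label{eq:polar}
\begin{split}
\sum_\alpha\big[(A_\alpha)_{ij}(A_\alpha)_{uv}+(A_\alpha)_{iu}(A_\alpha)_{jv}
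&+(A_\alpha)_{iv}(A_\alpha)_{ju}\big]\\
&=\delta_{ij}\delta_{uv}+\delta_{iu}\delta_{jv}+\delta_{iv}\delta_{ju}.
\end{split}
\end{equation}
Contracting with $D_{ij}D_{uv}$ gives (i). Contracting with $Y_{uv}$, where $Y$
is symmetric, gives
\[
\sum_\alpha\la A_\alpha,Y\ra A_\alpha+2\Phi(Y)=(\tr Y)I+2Y.
\]
The choices $Y=I$ and $Y=A_\beta$ yield (ii) and (iii).

For any matrices $Y$ and $Z$, it follows from (ii) that
\[
|\la Y,\Phi(Z)\ra|=\Big|\sum_\alpha\la A_\alpha Y,ZA_\alpha\ra\Big|
\leq\Big(\sum_\alpha\|A_\alpha Y\|^2\Big)^{1/2}
\Big(\sum_\alpha\|ZA_\alpha\|^2\Big)^{1/2}=\kappa\|Y\|\|Z\|.
\]
By (iii), we then have $t_\alpha\leq2\kappa+2=d+4\leq3d$. Finally,
$\|\Phi\|^2=\|T\|^2=\sum_\alpha t_\alpha^2\leq3d\cdot d\kappa$ by Lemma
\ref{lem:XL}. This completes the proof of Lemma \ref{lem:basic}.
\end{proof}

The first and the third term of \eqref{eq:three} differ by a trace over
$\Lambda$. This leads to the following inequality.

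\begin{lemma}\label{lem:master}
Let $(X,L)$ be the pair \eqref{eq:XL} of any finite family $(B_\mu)$. Then
\begin{equation}\label{eq:master}
2\la T,X\ra+\sum_\alpha\la A_\alpha,L(A_\alpha)\ra
\leq3\tr X+2\tr\big((\Phi+1)L|_\Lambda\big).
\end{equation}
\end{lemma}

\begin{proof}
The family $(B_\mu A_\alpha)_{\mu,\alpha}$ has the associated map $\Phi L$. By
\eqref{eq:skewtrace},
\[
\sum_{\mu,\alpha}\tr(B_\mu A_\alpha B_\mu A_\alpha)
=\sum_{\mu,\alpha}\la A_\alpha,B_\mu\ra^2-2\tr(\Phi L|_\Lambda)
=\la T,X\ra-2\tr(\Phi L|_\Lambda).
\]
Now take $D=B_\mu$ in \eqref{eq:three} and sum over $\mu$. The left hand side
becomes
\[
2\la T,X\ra+\sum_\alpha\la A_\alpha,L(A_\alpha)\ra-2\tr(\Phi L|_\Lambda).
\]
By \eqref{eq:skewtrace} and \eqref{eq:cs}, the right hand side becomes
\[
\tr X+2\sum_\mu\tr(B_\mu^2)+2\tr(L|_\Lambda)\leq3\tr X+2\tr(L|_\Lambda).
\]
This proves \eqref{eq:master}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}(B)}

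We keep the notation of Section \ref{sec:trace}. The proof has three steps. First
we dominate $T$ by a multiple of $I+W$, with $W\in\mathcal W$ of controlled norm.
Next we define a monotone cubic functional $Q$ and bound $Q(I+W)$ from above.
Finally we bound $Q(T)$ from below in terms of the eigenvalues $t_\alpha$.

\subsection{Domination of the Gram operator}

\begin{lemma}\label{lem:dual}
For every operator $X\geq0$ on $\R^d\otimes\R^d$,
\[
\la T,X\ra\leq4\sqrt d\,\big(\tr X+d\,\|X^-\|\big).
\]
\end{lemma}

\begin{proof}
We may assume that $\tr X=1$. Set $s=\|X^-\|$, and choose $(B_\mu)$ and $L$ as in
\eqref{eq:XL}. By Lemma \ref{lem:XL} and Lemma \ref{lem:basic}(iv),
\[
\tr\big((\Phi+1)L|_\Lambda\big)\leq(\|\Phi\|+d)\,s\leq(\sqrt3+1)\,d^{3/2}s.
\]
Hence Lemma \ref{lem:master} gives
\begin{equation}\label{eq:first}
2\la T,X\ra\leq\Big|\sum_\alpha\la A_\alpha,L(A_\alpha)\ra\Big|
+3+(2\sqrt3+2)\,d^{3/2}s.
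\end{equation}

To estimate the sum, we apply Lemma \ref{lem:master} to a second family. The
matrix $L(I)$ is positive semi-definite and has trace $1$. Define
\[
G=L(I)+\frac1dI,\qquad C_\mu=B_\mu G^{-1/4},\qquad
K(Y)=\sum_\mu C_\mu^tYC_\mu=G^{-1/4}L(Y)G^{-1/4}.
\]
Then $\tr G=2$. Since $G\geq I/d$, we have
\[
\|K|_\Lambda\|^2\leq d\,\|L|_\Lambda\|^2=ds^2.
\]
Let $(X',L')$ be the pair \eqref{eq:XL} of the family $(C_\mu C_\nu^t)_{\mu,\nu}$.
Then $L'=K^*K$, where $K^*(Z)=\sum_\nu C_\nu ZC_\nu^t$ is the adjoint of $K$.
Since $G$ commutes with $L(I)$ and $L(I)\leq G$,
\[
\tr X'=\sum_{\mu,\nu}\|C_\mu C_\nu^t\|^2=\tr\big(K(I)^2\big)
=\tr\big(L(I)^2G^{-1}\big)\leq\tr L(I)=1.
\]
The operator $K^*K|_\Lambda$ is positive semi-definite, and $\Phi+1\leq\kappa+1$.
Also $\la T,X'\ra\geq0$. Thus \eqref{eq:master}, applied to $(X',L')$, yields
\begin{equation}\label{eq:second}
\sum_\alpha\|K(A_\alpha)\|^2\leq3+2(\kappa+1)\|K|_\Lambda\|^2
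\leq3+(d+4)ds^2\leq3(1+ds)^2.
\end{equation}

On the other hand, by \eqref{eq:cs} and Lemma \ref{lem:basic}(ii),
\[
\sum_\alpha\|G^{1/4}A_\alpha G^{1/4}\|^2
=\sum_\alpha\tr\big((G^{1/2}A_\alpha)^2\big)
\leq\sum_\alpha\|G^{1/2}A_\alpha\|^2=\kappa\tr G\leq2d.
\]
As $\la A_\alpha,L(A_\alpha)\ra=\la G^{1/4}A_\alpha G^{1/4},K(A_\alpha)\ra$, the
Cauchy--Schwarz inequality and \eqref{eq:second} show that
\[
\Big|\sum_\alpha\la A_\alpha,L(A_\alpha)\ra\Big|\leq\sqrt{6d}\,(1+ds).
\]
We insert this in \eqref{eq:first}. Since $\sqrt6+3<8$ and $\sqrt6+2\sqrt3+2<8$,
we get $2\la T,X\ra\leq8\sqrt d\,(1+ds)$. This completes the proof of Lemma
\ref{lem:dual}.
\end{proof}

\begin{proposition}\label{prop:dom}
There exists $W\in\mathcal W$ such that
\[
\|W\|\leq d,\qquad T\leq4\sqrt d\,(I+W).
\]
\end{proposition}

\begin{proof}
Suppose not. Then the compact convex set
\[
\big\{4\sqrt d\,(I+W)-T\ :\ W\in\mathcal W,\ \|W\|\leq d\big\}
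\]
is disjoint from the closed cone of positive semi-definite operators. This cone
is self-dual. By strict separation, there is $X\geq0$ such that
\[
4\sqrt d\,\big(\tr X+\la W,X\ra\big)-\la T,X\ra<0
\]
for all $W\in\mathcal W$ with $\|W\|\leq d$. The maximum of $\la W,X\ra$ over
these $W$ is $d\|X^-\|$. This contradicts Lemma \ref{lem:dual}.
\end{proof}

\subsection{Estimation of the third tensor power}

Let $J=\{\beta:t_\beta\geq4\}$, and define $\psi\in(\R^d)^{\otimes4}$ by
\[
\psi_{ijuv}=\sum_{\beta\in J}t_\beta^{-1/2}(A_\beta)_{ij}(A_\beta)_{uv}.
\]
For a matrix $E$, let $E^{[r]}$ denote its action on the $r$-th factor of
$(\R^d)^{\otimes4}$. The matrices $A_\beta$ are symmetric and mutually orthogonal.
So Lemma \ref{lem:basic}(ii) gives, for $1\leq r\leq4$,
\begin{equation}\label{eq:psi}
\|\psi\|^2=\sum_{\beta\in J}t_\beta\leq d^2,\qquad
\|E^{[r]}\psi\|^2=\sum_{\beta\in J}\|EA_\beta\|^2\leq d\,\|E\|^2.
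\end{equation}

For $1\leq e,h\leq d$, define $\xi_{eh}\in(\R^d\otimes\R^d)^{\otimes3}$ by
\[
\xi_{eh}(i_1j_1,\,i_2j_2,\,i_3j_3)=\psi_{e\,i_1i_2i_3}\,\psi_{j_1j_2j_3\,h}.
\]
For a symmetric operator $H$ on $\R^d\otimes\R^d$, set
\[
Q(H)=\sum_{e,h}\la\xi_{eh},(H\otimes H\otimes H)\,\xi_{eh}\ra.
\]
If $0\leq H\leq H'$, then $H^{\otimes3}\leq H'^{\otimes3}$, as one sees by
replacing the factors one at a time. Hence
\begin{equation}\label{eq:mono}
0\leq H\leq H'\quad\Longrightarrow\quad Q(H)\leq Q(H').
\end{equation}

The point of taking three factors is that the term of top order in $W$ drops out
of $Q(I+W)$.

\begin{lemma}\label{lem:upper}
If $W\in\mathcal W$ and $\|W\|\leq d$, then $Q(I+W)\leq4d^4$.
\end{lemma}

\begin{proof}
By the singular value decomposition in $\Lambda\otimes\Lambda$, we can write
$W=\sum_aw_aE_a\otimes E'_a$. Here $(E_a)$ and $(E'_a)$ are orthonormal systems in
$\Lambda$, and $\sum_aw_a^2=\|W\|^2$. For arbitrary matrices $U_1,U_2,U_3$ and
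$V_1,V_2,V_3$, the definition of $\xi_{eh}$ gives
\begin{equation}\label{eq:product}
\sum_{e,h}\Big\la\xi_{eh},\bigotimes_{r=1}^3(U_r\otimes V_r)\,\xi_{eh}\Big\ra
=\la\psi,U_1^{[2]}U_2^{[3]}U_3^{[4]}\psi\ra\,
\la\psi,V_1^{[1]}V_2^{[2]}V_3^{[3]}\psi\ra.
\end{equation}
We expand $(I+W)^{\otimes3}$ into eight terms, and divide them into three cases
according to the number of factors $W$.

\textbf{Case I: no factor $W$.} This term contributes $\|\psi\|^4\leq d^4$.

\textbf{Case II: one or three factors $W$.} A tensor product of identity matrices
and an odd number of skew-symmetric matrices is skew-symmetric. Its quadratic form
vanishes at $\psi$. By \eqref{eq:product}, these four terms contribute $0$.

\textbf{Case III: two factors $W$}, in positions $r<r'$. By \eqref{eq:product},
the contribution is $\sum_{a,b}w_aw_bM_{ab}M'_{ab}$, where
\[
M_{ab}=\la\psi,E_a^{[r+1]}E_b^{[r'+1]}\psi\ra,\qquad
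M'_{ab}=\la\psi,(E'_a)^{[r]}(E'_b)^{[r']}\psi\ra.
\]
For $E,\tilde E\in\Lambda$, it follows from \eqref{eq:psi} that
\[
|\la\psi,E^{[r+1]}\tilde E^{[r'+1]}\psi\ra|
\leq\|E^{[r+1]}\psi\|\,\|\tilde E^{[r'+1]}\psi\|\leq d\,\|E\|\|\tilde E\|.
\]
So $M$ has operator norm at most $d$, and the same holds for $M'$. In particular,
every row of $M$ and every column of $M'$ has length at most $d$. Therefore
\[
\sum_{a,b}w_aw_bM_{ab}M'_{ab}
\leq\Big(\sum_{a,b}w_a^2M_{ab}^2\Big)^{1/2}
\Big(\sum_{a,b}w_b^2(M'_{ab})^2\Big)^{1/2}\leq d^2\|W\|^2\leq d^4.
\]

There are three terms in Case III. Adding all contributions completes the proof of
Lemma \ref{lem:upper}.
\end{proof}

\begin{lemma}\label{lem:lowerQ}
Let $\sigma=\sum_{\beta\in J}t_\beta^{1/2}(t_\beta/2-1)^2$. Then
\[
\sigma^2\leq4d^6+d^4\sqrt{Q(T)}.
\]
\end{lemma}

\begin{proof}
We may assume that $J$ is not empty. For a triple
$\boldsymbol\alpha=(\alpha_1,\alpha_2,\alpha_3)$, the inner product of $\xi_{eh}$
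with $A_{\alpha_1}\otimes A_{\alpha_2}\otimes A_{\alpha_3}$ is the $(e,h)$ entry
of the matrix
\[
Z_{\boldsymbol\alpha}=\sum_{\beta,\gamma\in J}(t_\beta t_\gamma)^{-1/2}
A_\beta A_{\alpha_1}A_\gamma A_{\alpha_2}A_\beta A_{\alpha_3}A_\gamma .
\]
Indeed, the indices are contracted in the order $e,i_1,j_1,j_2,i_2,i_3,j_3,h$.
Thus $Q(T)=\sum_{\boldsymbol\alpha}\|Z_{\boldsymbol\alpha}\|^2$. Define
\[
\omega=\sum_{\boldsymbol\alpha}
\la A_{\alpha_1}A_{\alpha_2}A_{\alpha_3},Z_{\boldsymbol\alpha}\ra.
\]
By Lemma \ref{lem:basic}(ii), we have
$\sum_{\boldsymbol\alpha}\|A_{\alpha_1}A_{\alpha_2}A_{\alpha_3}\|^2
=d\kappa^3\leq d^4$. Hence
\begin{equation}\label{eq:omega-up}
|\omega|\leq d^2\sqrt{Q(T)}.
\end{equation}

We now compute $\omega$. By the cyclic invariance of the trace,
\[
\omega=\sum_{\boldsymbol\alpha}\sum_{\beta,\gamma\in J}(t_\beta t_\gamma)^{-1/2}
\tr\big((A_{\alpha_1}A_\beta A_{\alpha_1})A_\gamma A_{\alpha_2}A_\beta
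(A_{\alpha_3}A_\gamma A_{\alpha_3})A_{\alpha_2}\big).
\]
The sums over $\alpha_1$ and $\alpha_3$ are evaluated by Lemma
\ref{lem:basic}(iii). Setting $c_\beta=t_\beta^{-1/2}(t_\beta/2-1)$, we obtain
\[
\omega=\sum_{\beta,\gamma\in J}c_\beta c_\gamma
\sum_\alpha\tr(A_\beta A_\gamma A_\alpha A_\beta A_\gamma A_\alpha).
\]
The inner sum is the third term of \eqref{eq:three} for $D=A_\beta A_\gamma$. The
first term of \eqref{eq:three} is non-negative. Using \eqref{eq:cs}, we see that
the inner sum is at most
\[
-\sum_\alpha\la A_\beta A_\alpha A_\beta,A_\gamma A_\alpha A_\gamma\ra
+t_\beta^2\delta_{\beta\gamma}+2\tr(A_\beta^2A_\gamma^2).
\]
Since $c_\beta>0$ for $\beta\in J$, we may sum these inequalities with the weights
$c_\beta c_\gamma$. With $\Psi(Y)=\sum_{\beta\in J}c_\beta A_\beta YA_\beta$, this
gives
\[
\omega\leq-\sum_\alpha\|\Psi(A_\alpha)\|^2+\sum_{\beta\in J}c_\beta^2t_\beta^2
+2\Big\|\sum_{\beta\in J}c_\beta A_\beta^2\Big\|^2.
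\]
By Lemma \ref{lem:basic}(iv), we have $c_\beta^2\leq t_\beta/4\leq3d/4$, and the
second term is at most $9d^4/4$. Also
$0\leq\sum_{\beta\in J}c_\beta A_\beta^2\leq(3d/4)^{1/2}\kappa I$, so the third
term is at most $3d^4/2$. Therefore
\begin{equation}\label{eq:omega-low}
\sum_\alpha\|\Psi(A_\alpha)\|^2\leq4d^4+|\omega|.
\end{equation}

Finally, Lemma \ref{lem:basic}(iii) shows that
\[
\sum_\alpha\la A_\alpha,\Psi(A_\alpha)\ra
=\sum_{\beta\in J}c_\beta\la A_\beta,\Phi(A_\beta)\ra=-\sigma.
\]
As $\sum_\alpha\|A_\alpha\|^2\leq d^2$, it follows that
$\sigma^2\leq d^2\sum_\alpha\|\Psi(A_\alpha)\|^2$. Combining this with
\eqref{eq:omega-up} and \eqref{eq:omega-low}, we complete the proof of Lemma
\ref{lem:lowerQ}.
\end{proof}

\subsection{The final estimate}

By Proposition \ref{prop:dom}, \eqref{eq:mono} and Lemma \ref{lem:upper},
\[
Q(T)\leq(4\sqrt d)^3\,Q(I+W)\leq256\,d^{11/2}.
\]
Lemma \ref{lem:lowerQ} then gives
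\[
\sigma^2\leq4d^6+16\,d^{27/4}\leq20\,d^{27/4}.
\]
For $\beta\in J$ we have $t_\beta/2-1\geq t_\beta/4$, and for $\beta\notin J$ we
have $t_\beta^{5/2}\leq8t_\beta$. Since $16\sqrt{20}<72$, we conclude that
\[
\sum_\alpha t_\alpha^{5/2}\leq16\,\sigma+8d^2\leq80\,d^{27/8}.
\]
H\"older's inequality gives
$\sum_\alpha t_\alpha^2\leq(\sum_\alpha t_\alpha)^{1/3}
(\sum_\alpha t_\alpha^{5/2})^{2/3}$. Using
$\sum_\alpha t_\alpha=d\kappa\geq d^2/2$, we arrive at
\[
\frac{\|T\|^2}{(\tr T)^2}
\leq\Big(\frac{d^2}{2}\Big)^{-5/3}\big(80\,d^{27/8}\big)^{2/3}
=(204800)^{1/3}\,d^{-13/12}\leq60\,d^{-13/12}.
\]
The $2$-eigenmap $f$ was arbitrary, so Theorem \ref{thm:restate}(b) holds.
\textbf{This completes the proof of Theorem \ref{thm:main}(B).}

\section{Proof of Theorem \ref{thm:main}(A)}

In this section, we bound $p_{d,k}$ by the quantities $p_{d,r}$ with
$2\leq r<k$, and then argue by induction. It is essential that $p_{d,1}=1/d$ does
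not occur in the bound.

\begin{proposition}\label{prop:rec}
For all $d\geq2$ and $k\geq3$,
\[
p_{d,k}\leq\frac4{d^2}+k^2p_{d,k-1}
+\frac12\sum_{r=2}^{k-2}\binom kr^2p_{d,\min\{r,k-r\}}.
\]
\end{proposition}

\begin{proof}
Let $f$ be a $k$-eigenmap with tensors $F_\alpha$, and let
$U=\sum_\alpha F_\alpha\otimes F_\alpha\in(\R^d)^{\otimes2k}$. Denote by $\Sym$
the average over all permutations of the $2k$ factors. Equation
\eqref{eq:eigenmap} says that
\begin{equation}\label{eq:sym}
\Sym U=\Sym(I\otimes\cdots\otimes I),
\end{equation}
with $k$ factors $I\in\R^d\otimes\R^d$ on the right. We take the inner product of
both sides with $U$.

On the right, we get the average, over all perfect matchings of the $2k$ indices,
of the corresponding complete contraction of $U$. A matching that joins two of the
first $k$ indices, or two of the last $k$, contributes $0$ because the $f_\alpha$
are harmonic. Each of the other $k!$ matchings contributes $\Theta_k$. There are
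$(2k)!/(2^kk!)$ matchings in all, so the result is
$2^k\Theta_k/\binom{2k}k$.

On the left, there are $\binom kr^2(k!)^2$ permutations that move exactly $r$ of
the first $k$ positions to the last $k$ positions. Since the tensors $F_\alpha$
are symmetric, each of them contributes
\[
y_r=\sum_{\alpha,\beta}\tr\Big(\big(F_\alpha^{(r)}(F_\beta^{(r)})^t\big)^2\Big).
\]
Hence \eqref{eq:sym} implies that
\begin{equation}\label{eq:yr}
\sum_{r=0}^k\binom kr^2y_r=2^k\Theta_k.
\end{equation}

We have $F_\alpha^{(k-r)}=(F_\alpha^{(r)})^t$, and so $y_{k-r}=y_r$. Moreover
$y_0=y_k=\sum_{\alpha,\beta}\la F_\alpha,F_\beta\ra^2=\|T(f)\|^2$. For
$1\leq r\leq k-1$, it follows from \eqref{eq:cs} and Lemma \ref{lem:lower} that
\[
|y_r|\leq\sum_{\alpha,\beta}\|F_\alpha^{(r)}(F_\beta^{(r)})^t\|^2
=\|T_r(f)\|^2\leq p_{d,r}\,\Theta_k^2.
\]
In particular $|y_1|=|y_{k-1}|\leq p_{d,k-1}\Theta_k^2$, and
$|y_r|\leq p_{d,\min\{r,k-r\}}\Theta_k^2$ for $2\leq r\leq k-2$. Finally,
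\[
\frac{2^k}{\Theta_k}=\prod_{j=1}^k\frac{2j}{d+2j-2}\leq\frac8{d(d+2)}\leq\frac8{d^2},
\]
because every factor is at most $1$. Dividing \eqref{eq:yr} by $2\Theta_k^2$ and
taking the supremum over $f$, we complete the proof of Proposition \ref{prop:rec}.
\end{proof}

Fix $d$, and define
\[
b_k=\max_{2\leq j\leq k}\frac{d^{13/12}\,p_{d,j}}{(j!)^2}.
\]
By Theorem \ref{thm:restate}(b), we have $b_2\leq15$. Let $k\geq3$ and
$2\leq r\leq k-2$. Then
\[
\binom kr^2\frac{d^{13/12}\,p_{d,\min\{r,k-r\}}}{(k!)^2}
\leq\frac{b_{k-1}}{(\max\{r,k-r\}!)^2}
\leq\frac{b_{k-1}}{(\lceil k/2\rceil!)^2}.
\]
Proposition \ref{prop:rec} therefore gives
\[
b_k\leq\frac4{(k!)^2}+(1+\eta_k)\,b_{k-1},\qquad
\eta_k=\frac{k-3}{2(\lceil k/2\rceil!)^2}.
\]
Grouping the terms $k=2j-1$ and $k=2j$, we find
\[
\sum_{k\geq3}\eta_k=\sum_{j\geq2}\frac{4j-7}{2(j!)^2}
=\frac18+\frac5{72}+\frac1{128}+\cdots<\frac14 .
\]
Also $\sum_{k\geq3}4/(k!)^2<1/4$. By induction on $k$,
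\[
b_k\leq\Big(15+\sum_{j=3}^k\frac4{(j!)^2}\Big)\prod_{j=3}^k(1+\eta_j)
\leq\frac{61}{4}\,e^{1/4}<20.
\]
This is Theorem \ref{thm:restate}(a).
\textbf{This completes the proof of Theorem \ref{thm:main}(A).}

\section{Proof of Corollary \ref{cor:main}}

Let $k\geq2$, and let $f:S^m\to S^n$ be a $k$-eigenmap with $n\leq Cm$. As
$C\geq1$, we have $n+1\leq C(m+1)$. By Theorem \ref{thm:main}(A),
\begin{equation}\label{eq:cor}
(m+1)^{1/12}\leq20\,C\,(k!)^2,
\end{equation}
which proves the first assertion.

Now let $f$ be a $k$-eigenmap with $n\leq m$. If $k=1$, then $f$ is a linear
isometric embedding, so $n=m$ and $f$ is an isometry. If $k\geq2$, then
\eqref{eq:cor} with $C=1$, together with $k!\leq k^k$, gives
\[
2k\log k\geq\frac{\log m}{12}-\log20.
\]
For large $m$, there is nothing to prove when $k>\log m$. Otherwise
$\log k\leq\log\log m$, and hence
\[
k\geq\frac{\log m-12\log20}{24\log\log m}
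\geq\Big(\frac1{24}-\varepsilon\Big)\frac{\log m}{\log\log m}
\]
for all sufficiently large $m$. This proves the second assertion.

\begin{thebibliography}{99}

\bibitem{DW} M. P. do Carmo and N. R. Wallach, Minimal immersions of spheres into
spheres, Ann. of Math. (2) 93 (1971), 43--62.

\bibitem{EL} J. Eells and L. Lemaire, \emph{Selected topics in harmonic maps},
CBMS Regional Conf. Ser. in Math. 50, Amer. Math. Soc., 1983.

\bibitem{ER} J. Eells and A. Ratto, \emph{Harmonic maps and minimal immersions
with symmetries}, Ann. of Math. Stud. 130, Princeton Univ. Press, 1993.

\bibitem{FHW} Y. Fu, M.-C. Hong and W. Wang, Harmonic self-maps of round spheres
in every degree, arXiv:2612.28851.

\bibitem{GT} H. Gauchman and G. Toth, Constructions of harmonic polynomial maps
between spheres, Geom. Dedicata 50 (1994), 57--79.

\bibitem{HMX} H. He, H. Ma and F. Xu, On eigenmaps between spheres, Bull. London
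Math. Soc. 35 (2003), 344--354.

\bibitem{HWY} P. Hrube\v{s}, A. Wigderson and A. Yehudayoff, An asymptotic bound
on the composition number of integer sums of squares formulas, Canad. Math. Bull.
56 (2013), 70--79.

\bibitem{Pe} A. Peres, Separability criterion for density matrices, Phys. Rev.
Lett. 77 (1996), 1413--1415.

\bibitem{Pz} D. Petz, Sufficiency of channels over von Neumann algebras, Quart. J.
Math. Oxford (2) 39 (1988), 97--108.

\bibitem{QT} C. Qian and Z. Tang, The Wood problem on polynomial maps from a
sphere to itself, arXiv:2612.42817.

\bibitem{S} R. T. Smith, Harmonic mappings of spheres, Amer. J. Math. 97 (1975),
364--385.

\bibitem{Ta} Z. Tang, New constructions of eigenmaps between spheres, Internat. J.
Math. 12 (2001), 277--288.

\bibitem{T1} G. Toth, Operators on eigenmaps between spheres, Compositio Math. 88
(1993), 317--332.

\bibitem{T2} G. Toth, \emph{Finite M\"obius groups, minimal immersions of spheres,
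and moduli}, Universitext, Springer, 2002.

\bibitem{W} R. Wood, Polynomial maps from spheres to spheres, Invent. Math. 5
(1968), 163--168.

\end{thebibliography}

\end{document}
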